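# A proof of Schwartz's conjecture on complex hyperbolic triangle groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex hyperbolic $(p,q,r)$ triangle group with $3\le p\le q\le r\le\infty$ is discrete and faithful if and only if neither $I_1I_3I_2I_3$ nor $I_1I_2I_3$ is elliptic.

## 1. Introduction

Let $3\le p\le q\le r\le\infty$ with $(p,q,r)\ne(3,3,3)$, and let
$$G=\langle\sigma_1,\sigma_2,\sigma_3\mid \sigma_j^2,\ (\sigma_2\sigma_3)^p,\ (\sigma_3\sigma_1)^q,\ (\sigma_1\sigma_2)^r\rangle .$$
A *complex hyperbolic $(p,q,r)$ triangle group* is a representation $G\to\mathrm{PU}(2,1)$ sending each $\sigma_j$ to a complex involution $I_j$. The three mirrors are required to meet at angles $\pi/p,\pi/q,\pi/r$ and to have linearly independent polar vectors. Put $W_A=I_1I_3I_2I_3$ and $W_B=I_1I_2I_3$.

**Theorem.** *A complex hyperbolic $(p,q,r)$ triangle group is discrete and faithful if and only if neither $W_A$ nor $W_B$ is elliptic. If $p\le 9$, it is discrete and faithful if and only if $W_A$ is not elliptic.*

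This criterion was conjectured by Schwartz [S2]. It was known in the following cases:

- $(\infty,\infty,\infty)$, by Goldman–Parker [GP] and Schwartz [S1], with a recent short proof by Gongopadhyay–Pratoussevitch [GoP];
- $p$ sufficiently large, by Schwartz [S3];
- $(3,3,n)$ and $(3,3,\infty)$, by Parker–Wang–Xie [PWX] and Parker–Will [PW];
- $(3,n,\infty)$, by Xu–Wang–Xie [XWX];
- $(4,4,\infty)$, by Jiang–Wang–Xie [JWX].

Xu–Zhang [XZ] give a sufficient condition for $(n,\infty,\infty)$. Groups with $W_A$ parabolic in the families $(4,4,n)$ and $(n,\infty,\infty)$ are studied in [MX, Q]. Which of the two words becomes elliptic first is studied in [Gr, LP].

The theorem extends the discreteness theorem of [JWX] from one triple to all triples, and its proof does not use the earlier cases. We do not study the manifolds at infinity.

**Method.** As in [PWX, PW, JWX, XZ], we use isometric spheres based at the vertex of order $r$. We replace the Poincaré polyhedron theorem by a local-to-global argument for functions without peaks on a graph, in the spirit of [BCCV]. Sections 3 and 4 show that peaks can occur only along orbits of conjugates of $W_B$. Section 5 controls those peaks by a convex sequence $|H_k|$. In the ideal case, the hypersurface $|H_0|=|H_{-1}|$ is the wall used in [GoP].

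The words defining $W_A$ and $W_B$ have infinite order in $G$, so the condition is necessary. From now on we assume that neither is elliptic. The assumption on $W_B$ will be needed only for $p\ge10$.

## 2. Parameters

The Hermitian form on $\mathbb C^{2,1}$ is linear in the first variable. Let $a,b,c$ be the cosines of $\pi/p,\pi/q,\pi/r$, and let $x\ge y\ge z$ be their squared sines. Note that $z\le 1/2$.

Up to complex conjugation, we can choose polar vectors with
$$\langle n_j,n_j\rangle=2,\quad\langle n_2,n_3\rangle=-2a,\quad\langle n_1,n_3\rangle=-2b,\quad\langle n_2,n_1\rangle=-2ce^{i\varphi},\quad 0\le\varphi\le\pi .$$
The maps $R_ju=u-\langle u,n_j\rangle n_j$ lift the $I_j$ and define a linear representation of $G$. Put
$$K=a^2+b^2+2abc\cos\varphi,\qquad d=4(K-z),\qquad t=8abc\sin\varphi,\qquad\tau=t^2/16 .$$
The Gram determinant of the $n_j$ is $-2d$, so $d>0$. The product $R_1R_2R_3$ has trace $T=1+d+it$ and characteristic polynomial $\zeta^3-T\zeta^2-\bar T\zeta+1$.

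Since $W_A$ is not elliptic, $|\langle R_3n_2,n_1\rangle|\ge2$. That is,
$$|2ab+ce^{i\varphi}|\ge1,\qquad\text{equivalently}\qquad K\ge x+y-2xy+z/2.\tag{A}$$
In particular $K\ge\max(x,y)$ if $p\ge4$.

Call the parameters **bent** if $p\ge4$ and $\cos\varphi<0$. Call them **critical** if moreover $p\ge9$ and $t^2<8$.

**Lemma 2.1.** *For bent parameters,*
$$\tau\ge4a^2b^2(1-a^2b^2-z/2)-z^2/4.\tag{2.1}$$
*If $p\le8$ then $\tau\ge1/2$, except for $(4,4,4)$, where $\tau\ge7/16$. If $p=9$ then $\tau>0.41$.*

*Proof.* Inequality (2.1) follows from $z/2-2a^2b^2\le2abc\cos\varphi<0$. For $p=q=4$ its right side is $3/4-z/2-z^2/4$, which gives the claim.

Otherwise replace $z$ by $y$. This gives the lower bound
$$4(1-x)(1-y)(x+y/2-xy)-y^2/4,$$
which is concave in $y$. For $p=4<q$ it equals $1-y-y^2/4>1/2$. For $5\le p\le9$ it equals $\sin^2(2\pi/p)$ at $y=0$ and exceeds $1/2$ at $y=x$. ∎

**Lemma 2.2.** *For critical parameters we can write*
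$$T=\mu+2L\lambda,\qquad\mu=e^{im},\quad\lambda=e^{i\gamma},\quad\gamma=(\pi-m)/2,$$
*with $L\ge1$, $28^\circ\le m\le52^\circ$ and $m\ge2\pi/p$. Moreover $d\ge\max(3/8,4x)$ and $t^2\ge375/64$. If $t^2<6$ then $d<1/2$. If $p=9$, then (A) alone implies all of this, with $L>1$.*

*Proof.* Put $\Delta=d/4$ and $s=x+y+z$. Here $x<0.117$, and (A) gives $\Delta\ge x\ge s/3$. We have
$$\tau=4\Delta-(s+\Delta)^2+4(xy+yz+zx)-4xyz.$$
Since $xy+yz+zx\le s^2/3$, it follows that
$$t^2\le16d-d^2.\tag{2.2}$$

*A lower bound for $t$.* The quantity $\tau-4\Delta+4\Delta^2$ increases with $\Delta$. When equality holds in (A), it equals
$$4xy-2z(x+y)+\tfrac34z^2-8xy(x+y)+6xyz+12x^2y^2.$$
This decreases in $z$, so it is at least
$$y\,\big[\,2x-8x^2-y(\tfrac54+2x-12x^2)\,\big].$$
The bracket decreases in $y$. It equals $x(3-4x)(1-12x)/4$ at $y=x$, and $(12x-1)(5-28x)/48$ at $y=1/12$. So it is nonnegative if $q\ge11$.

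If $q\le10$, the displayed product exceeds $-1/256$, and $\Delta\ge\frac32y-2y^2\ge1/8$. Therefore
$$t^2\ge16d-4d^2-\tfrac1{16},\qquad\text{and}\qquad t^2\ge16d-4d^2\ \text{ if }d<\tfrac12.\tag{2.3}$$
The first bound exceeds $8$ for $3/5\le d\le1$. Also, (A) allows $d=1$, and $t$ increases with $d$ while $\cos\varphi<0$. Hence $d<3/5$.

*The eigenvalues.* The number $e^{i\alpha}$ is an eigenvalue exactly when
$$\psi(\alpha):=\cos\tfrac\alpha2\,\big(d+4\sin^2\tfrac\alpha2\big)-t\sin\tfrac\alpha2$$
vanishes. We have $\psi(0)>0$. Let $m$ be the first positive zero, and put $n=\sin(m/2)$. The characteristic polynomial factors as $(\zeta-\mu)(\zeta^2-2L\lambda\zeta+\lambda^2)$ with $L$ real, and
$$d=2n(L-n),\qquad t=2(L+n)\sqrt{1-n^2}.$$
In particular $L>0$.

Suppose $1/2\le d<3/5$. Then (2.3) gives $t^2>6.9$, so $|T|>3$ and $L>1$. It also gives $t\tan26^\circ>d+4\sin^226^\circ$; by concavity it is enough to check $d=1/2$ and $d=3/5$. Thus $m<52^\circ$.

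Suppose $d<1/2$. By (2.3), $\psi(\alpha)\le0$ when $4\sin^2(\alpha/2)=d$. So $4n^2\le d$ and $m<42^\circ$. If $L<1$, the quadratic factor has two distinct roots of modulus one. Since $W_B$ is not elliptic, one of them is $\mu$. Then $L=3n-4n^3$ and $d=4n^2-8n^4<4n^2$, a contradiction. Hence $L\ge1$.

In this last case, $L\le1$ implies $d\le2n(1-n)\le\sqrt d-d/2$, that is, $d\le4/9$. For $p=9$ we have $d\ge4x>4/9$, so $L>1$ without any assumption on $W_B$.

*The remaining bounds.* Inequality (2.2) reads $(L-3n)^2\le4Ln^3$. As $L\ge1$, this forces $n\ge1/4$. Hence $m>28^\circ$, $d\ge3/8$ and $t^2\ge375/64$. Finally,
$$\psi(2\pi/p)=4a\big(b^2+c^2+2bc\cos(\varphi+\pi/p)\big)\ge0,\tag{2.4}$$
and likewise $\psi(2\pi/r)\ge0$. Since $\psi<0$ on $(m,\gamma)$ and $2\pi/p<\gamma$, we get $2\pi/p\le m$. ∎

Thus **$\tau>0.366$ and $t>2.42$ for all bent parameters.**

## 3. Vertices, polygons and separation

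### The tiling

Let $v$ be the vector orthogonal to $n_1,n_2$ with $\langle v,n_3\rangle=-1$. Then $\langle v,v\rangle=-h$, where $h=2z/d\ge0$.

A *vertex* is a coset of $G_0=\langle\sigma_1,\sigma_2\rangle$. We attach the vector $gv$ to $gG_0$ and use the same letter for both, without assuming that this assignment is injective.

*Edges* are the translates of $\{v,\sigma_3v\}$. *Polygons* are the translates of $\langle\sigma_2,\sigma_3\rangle v$ and $\langle\sigma_1,\sigma_3\rangle v$. This is the usual tiling of the hyperbolic plane by $p$-gons and $q$-gons, with $2r$ polygons alternating around each vertex. Two distinct vertices are *neighbours* if they lie in a common polygon.

In Sections 3 and 4 the two polygon types play symmetric roles. We write $P$ for the order of the type under discussion, $(a,x)$ for its constants, and $(b,y)$ for those of the other type. Always $z\le\min(x,y)$.

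Put $[k]=\sin(k\pi/P)/\sin(\pi/P)$. The vertices of $\langle\sigma_2,\sigma_3\rangle v$ other than $v$ are, in cyclic order,
$$u_k=v+[k]\big([k]n_3+[k-1]n_2\big),\qquad1\le k\le P-1.$$
For $P=\infty$ the indices are $1,2,\dots$ and $\dots,P-2,P-1$, and formulas are read as limits; thus $[k]=[P-k]=k$.

Write $u_k=v+\delta/\rho^2$, where
$$\rho=1/[k],\qquad\delta=n_3+\ell n_2,\qquad\ell=[k-1]/[k].$$
Then $\langle\delta,v\rangle=-1$ and $\rho^2=\frac12\langle\delta,\delta\rangle=1-2a\ell+\ell^2$. Using $G_0$, we represent every neighbour of $v$ by such a vector $\delta$.

Neighbours joined to $v$ by an edge are called *ends*. They have $\rho=1$. We label them cyclically as $\delta_i$, with $i$ modulo $2r$, so that
$$\delta_0=n_3,\qquad R_2\delta_i=\delta_{1-i},\qquad R_1\delta_i=\delta_{-1-i}.$$
The segments $[\delta_i,\delta_{i+1}]$ are called *sides*; they correspond to the polygons at $v$. Distances between ends, or between sides, are cyclic distances of indices. A *corner* is a pair of ends at distance 2.

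The other neighbours are called *diagonals*. A diagonal has the form $(1-\nu)\delta_i+\nu\delta_{i+1}$, where $\nu=\ell/(2a)$ and
$$\nu,\ 1-\nu\ge\frac1{4a^2},\qquad\rho^2=1-4a^2\nu(1-\nu)\le\frac1{4a^2}.$$
It is *short* if $k\in\{2,P-2\}$. Otherwise it is *long*, and then $P\ge6$ and $\rho\le1/[3]$.

### Inner products

For points on sides, define $\rho^2=\frac12\langle\delta,\delta\rangle$ and
$$\Gamma(\delta,\delta')=-\tfrac12\langle\delta,\delta'\rangle,\qquad X(\delta,\delta')=\rho^2+\rho'^2+2\Gamma(\delta,\delta').$$
On consecutive sides,
$$\Gamma(n_3+\ell n_2,\ n_3+\ell'n_1)=a\ell+b\ell'-1+\ell\ell'ce^{i\varphi}.\tag{3.1}$$

Put $\{j\}=\sin(j\pi/r)/\sin(\pi/r)$ and $c_j=\cos(j\pi/r)$, and set
$$\eta_j=\{j+1\}n_2+\{j\}e^{i\varphi}n_1,\qquad w_j=a\{j+1\}+b\{j\}e^{i\varphi}.$$
Reflection in $\eta_j$ sends $\delta_0$ to $\delta_{2j+1}=\delta_0+2\bar w_j\eta_j$. Using $\langle\eta_j,\eta_0\rangle=2c_j$ and $\Gamma(\delta_0,\delta_{2j})=\Gamma(\delta_{2j+1},\delta_1)$, we obtain
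$$\Gamma(\delta_0,\delta_{2j+1})=2|w_j|^2-1,\qquad\Gamma(\delta_0,\delta_{2j})=2K\{j\}^2-1+\frac{it\{j\}c_j}{2c}.\tag{3.2}$$

**Lemma 3.1.** *For two ends at odd distance at least 3, $\Gamma\ge1$.*

*Proof.* By (A),
$$|w_1|^2=|2ab+ce^{i\varphi}|^2+(4a^2-1)(c^2-b^2)\ge1,\tag{3.3}$$
and symmetrically $|w_{-2}|\ge1$.

For finite $r$, the function $|w_j|^2$ of a real variable $j$ is a constant plus a sinusoid of period $r$. The set where it is less than 1 is an arc containing $0$, so it lies in $(-2,1)$. For $r=\infty$, use convexity in $j$ and $|w_0|,|w_{-1}|\le1$. ∎

### Separation

Fix a negative vector $o$ and put $f(u)=|\langle u,o\rangle|^2$. We say $u$ is *lower* than $u'$ if $f(u)<f(u')$.

When working at $v$, scale $o$ so that $\langle v,o\rangle=-1$, and set $Z(\delta)=\rho^2-\langle\delta,o\rangle$. For a neighbour $u$ we have $Z=\rho^2\langle u,o\rangle/\langle v,o\rangle$. So **$u$ is lower than $v$ exactly when $|Z|<\rho^2$.**

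The form $\|\cdot\|^2=\frac12\langle\cdot,\cdot\rangle$ is positive semidefinite on $v^\perp$, and
$$\operatorname{Re}Z=\|\delta-o\|^2-\tfrac12\langle o,o\rangle>0,\qquad\operatorname{Re}X=\|\delta-\delta'\|^2.\tag{3.4}$$
Also $Z+\bar Z'-X=\langle\delta-o,\delta'-o\rangle-\langle o,o\rangle$. By Cauchy–Schwarz,
$$|Z+\bar Z'-X|\le2\sqrt{\operatorname{Re}Z\operatorname{Re}Z'}.\tag{3.5}$$
In particular $\sqrt{\operatorname{Re}X}\le\sqrt{\operatorname{Re}Z}+\sqrt{\operatorname{Re}Z'}$.

By (3.2) and (3.4), only finitely many neighbours of a given vertex have $f$ below a given bound.

Let $\mathcal B(\rho,\rho')$ be the set of $X\in\mathbb C$ for which (3.5) has a solution with $|Z|<\rho^2$, $|Z'|<\rho'^2$ and positive real parts. This set is convex and invariant under conjugation. Call two neighbours of $v$ **separated** if $X\notin\mathcal B(\rho,\rho')$. Separated neighbours are never both lower than $v$.

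**Lemma 3.2.** *Put $e=\rho\rho'-\operatorname{Re}\Gamma$ and $R=\rho^2+\rho\rho'+\rho'^2$. Each of the following implies separation.*

- **(S1)** $e\le0$.
- **(S2)** $(\operatorname{Im}\Gamma)^2\ge e(R-e)$.
- **(S3)** $2|\operatorname{Im}\Gamma|\ge\rho^2\sqrt{1+s^2}+\rho'^2\sqrt{1+s^{-2}}$ *for some $s>0$.*

*Proof.* Let $X\in\mathcal B$. The right side of (3.5) is at most $s\operatorname{Re}Z+s^{-1}\operatorname{Re}Z'$. Taking imaginary parts contradicts (S3).

Now take $s=\rho'/\rho$ and $k=\rho^2\rho'/(\rho+\rho')$, so that $k=s(\rho^2-k)$. Then
$$|Z-k|^2<(\rho^2-k)^2+2k(\rho^2-\operatorname{Re}Z)\le\big(\rho^2-k+s(\rho^2-\operatorname{Re}Z)\big)^2.$$
Hence $|Z-k|+s\operatorname{Re}Z<\rho^2-k+\rho\rho'$. Add the symmetric inequality for $Z'$. Since $k+k'=\rho\rho'$, we get $|X-\rho\rho'|<R$. This is the negation of (S2), and (S1) is a special case of (S2). ∎

**Lemma 3.3.** *Suppose an end of a side of order $P$ has $|Z|\ge1$ and $\operatorname{Re}Z\le\cos(2\pi/P)$. Then no neighbour on that side is lower than $v$.*

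*Proof.* Let the end be $\delta_0$, and put $\xi=\operatorname{Re}Z$ and $\epsilon=a-\sqrt\xi$. Since
$$a\ge\sqrt{(1+\xi)/2}\ge(1+\sqrt\xi)/2,$$
we have $\epsilon\ge0$ and $2(1-\epsilon)^2\le1+\xi$. Using $1+\ell^2\ge2\ell$, we obtain
$$|Z+\ell^2|^2\ge(1+\ell^2)^2-2\ell^2(1-\xi)\ge(1+\ell^2-2\ell\epsilon)^2 .$$
Now $Z(\delta_0+\ell n_2)=Z+\ell^2-\ell\langle n_2,o-\delta_0\rangle$, and $|\langle n_2,o-\delta_0\rangle|\le2\sqrt\xi$. So $|Z(\delta_0+\ell n_2)|\ge1+\ell^2-2a\ell=\rho^2$. ∎

## 4. Pairs of neighbours

### An end and a nearby diagonal

Consider an end, and a side whose two ends are at distance 2 and at distance 1 or 3 from it. Let $u_k$ be a diagonal on that side, counted from the end at odd distance. Put
$$A=[k],\quad B=[k-1],\quad C=\cos\frac{(k-1)\pi}P=A-aB,\quad M=A+\frac1A,\quad\beta=1-2y,$$
and let $g=A\operatorname{Re}\Gamma$ for this pair. By (3.2), Lemma 3.1 and (A),
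$$A|\operatorname{Im}\Gamma|=\frac{Bt}{4a},\qquad g\ge\beta C+\frac{zB}{2a}.\tag{4.1}$$
Condition (S2) becomes
$$\tau\ge a^2(1-g)(M+g)/B^2.\tag{4.2}$$
To verify (4.2), we may replace $g$ by any lower bound that is at least $(1-M)/2$.

**Lemma 4.1.** *For bent parameters such a pair is separated, unless the odd distance is 1 and $k=2$.*

*Proof.* Here $\beta\ge0$. If $P\ge5$, then either $\tau\ge1/2$ or $p\ge9$.

*Case $k=2$, with odd distance 3.* Lemma 3.1 and $K\ge x$ give $g\ge C=a$. So we need $\tau\ge a(1-a)(3a^2+\frac12)$. The right side is always less than $7/16$, and is less than $0.2$ if $P\ge9$.

*Case $k=3$, $P\ge5$.* Here $g\ge1-\epsilon$, where $\epsilon=2(x+y-2xy)-z\in[0,1]$. We need $4\tau\ge\epsilon(M+1-\epsilon)$. By (2.1), $4\tau\ge8a^2b^2\epsilon$. Using $z\le x$ and $y\le\frac12$,
$$8a^2b^2+\epsilon\ge5-5x\ge4-4x+\frac1{3-4x}=M+1,$$
where the second inequality holds because $x<0.346$.

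*Case $k=P-2$, $P\ge6$.* Condition (S3) with $s=3/4$ reads $t\ge(5a^2+\frac53)/(4a^2-1)$. The right side is less than $2.71$ for $P\ge6$, and less than $2.41$ for $P\ge9$.

*Case $k=4$, $P\ge7$.* Here $g\ge0$ and $M\le\frac92-8x$. So
$$a^2M/B^2\le(1-x)(\tfrac92-8x)/(3-4x)^2\le\tfrac12,$$
which suffices when $\tau\ge\frac12$. If $p\ge9$, then $g\ge\cos40^\circ\cos60^\circ>0.38$ and $M>3$. The right side of (4.2) is then less than $0.35$.

*Case $5\le k\le P-3$.* Here $P\ge8$ and $1/A<0.415$.

First suppose $C\ge0$, so $g\ge0$. The bound $a^2(aB+C+0.415)/B^2$ for the right side of (4.2) is largest at $k=5$. With $\omega=\cos(2\pi/P)$, its value there is
$$\frac14+\frac{2\omega-0.585}{16\omega^2}<0.36 .$$

Now suppose $C<0$, so $g\ge C$. We have $C\ge(1-M)/2$, because $M\ge3-4x$ and $C\ge-\cos(4\pi/P)=8a^2x-1$. Put $s=(1-C)/B$ and use $1-C^2=xB^2$. At $g=C$ the right side of (4.2) equals
$$a^2\Big(as+x-s^2+\frac{s^2+x}{2A}\Big)\le(1-x)(0.316+0.893x),$$
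where we maximised over $s$. This is less than $0.364$ for $P\ge10$. For $P=8,9$ it is less than $0.39$, and there $\tau>0.41$. ∎

### Distant pairs

Call two neighbours of $v$ *distant* if they lie neither on one side nor on two consecutive sides.

**Proposition 4.2.** *Distant neighbours are not both lower than $v$. If one of them is an end, they are separated.*

*Proof.* **Step 1: a formula for sides at even distance.** Let the distance be $2j$, with $1\le j\le r/2$. Take $\delta=\delta_0+\ell n_2$, and let $\delta'$ be the reflection of $\delta_0+\ell'n_2$ in $\eta_j$. With $w(\ell)=\bar w_j-\ell c_j$,
$$\Gamma=2w(\ell)\overline{w(\ell')}-\tfrac12\big(\rho^2+\rho'^2-(\ell-\ell')^2\big).$$

The function $|w(\ell)|^2-\rho^2$ is concave in $\ell$. By Lemma 3.1 it is nonnegative at $\ell=0$, and also at $\ell=2a$ if $j\ge2$. If $j=1$, it is nonnegative at $\ell_*=2a-1/(2a)$ by (A). Hence $|w(\ell)|\ge\rho$ on $[0,\ell_*]$, an interval containing all the diagonals. On that interval,
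$$e\le\tfrac12c_j^2(\ell-\ell')^2,\qquad(\operatorname{Im}\Gamma)^2=\frac{\tau\{j\}^2c_j^2(\ell-\ell')^2}{a^2c^2}.\tag{4.3}$$

**Step 2: parameters that are not bent.** If $p\ge4$, then $K\ge1$, so $\operatorname{Re}\Gamma\ge1$ for ends at distance at least 2. If $p=3$, then $4Kc^2\ge(\frac32+2z)(1-z)\ge1$, so the same holds at distance at least 3. Also, triangles have no diagonals.

By bilinearity, (S1) therefore handles every distant pair except those in Step 1 with $j=1$, $P\ge4$ and $\ell,\ell'\in[0,\ell_*]$.

For those pairs, $e$ is separately convex in $\ell$ and $\ell'$, and $e\le0$ when $\ell=\ell'$. So it suffices to check $(\ell,\ell')=(0,\ell_*)$. There
$$\operatorname{Re}\Gamma=\frac{2|w_1|^2-1}{4a^2}+\Big(1-\frac1{4a^2}\Big)(2K-1),\qquad\rho\rho'=\frac1{2a}.$$
Clearly $e\le0$ if $K\ge1$. If $p=3$, then $b=\frac12$ and $K\ge\frac12$, and (3.3) gives $2|w_1|^2-1\ge(4a^2+1)/2\ge2a$. So again $e\le0$.

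From now on the parameters are bent.

**Step 3: pairs containing an end.** By Lemmas 3.1 and 4.1, two configurations remain. One is a pair of ends at even distance $2j\ge4$. The other is an end and a diagonal whose side has its ends at such a distance $2j$ and at an odd distance at least 3.

Put $N=\{j\}^2\ge4c^2$ and $\epsilon=2-2KN$. If $\epsilon\le0$, use (S1). Otherwise, since $K\ge z$,
$$\big(\operatorname{Im}\Gamma(\delta_0,\delta_{2j})\big)^2=\frac{t^2N(1-zN)}{4c^2}\ge\frac{t^2N}{8c^2}\,\epsilon\ge\frac{t^2\epsilon}2.$$

For two ends, (S2) follows if $t^2N/(8c^2)\ge3-\epsilon=1+2KN$. This is clear when $t^2\ge6$. If $t^2<6$, then $Kc^2<(\frac18+z)(1-z)<0.22$ by Lemma 2.2. In that case
$$\frac N{c^2}\Big(\frac{t^2}8-2Kc^2\Big)>4(0.73-0.44)>1 .$$

For a diagonal, let $\nu$ be its weight on the end at even distance. Since $\epsilon\le2a^2$ and $1-\rho\ge2a^2\nu(1-\nu)$,
$$e\le\nu\epsilon-2a^2\nu(1-\nu)\le\nu^2\epsilon .$$
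As $t^2/2>2.9>R$, condition (S2) holds.

**Step 4: two diagonals at even distance.** By (4.3), it suffices that $2\tau\{j\}^2/c^2\ge a^2R$. We always have $a^2R\le3/4$. This settles $j\ge2$, and also $p\le9$.

Let $j=1$ and $p\ge10$. If one diagonal is long, then $a^2R<0.62<2\tau$. If both are short, then either $\ell=\ell'$ and $e\le0$, or $|\ell-\ell'|=2a-1/a>0.85$. In the latter case $|\operatorname{Im}\Gamma|>\frac12>R/2$, so (S2) holds.

**Step 5: two diagonals at odd distance at least 3.** Suppose both are lower than $v$. By Step 3 and Lemma 4.1, none of the four ends of their sides is lower than $v$.

The function $s(\delta)=\operatorname{Re}Z-\rho^2$ is affine on each side. Consider the side of type $(a,x)$, with end values $s_1\le s_2$. Lemma 3.3 gives $s_1>-2x$. Since $s<0$ at the diagonal, $s_1<0$ and $s_2<(4a^2-1)|s_1|$. So $s<2x(1-2x)$ at the midpoint. Similarly $s<2y(1-2y)$ at the midpoint of the other side.

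At the two midpoints $\rho^2=x$ and $\rho'^2=y$. Averaging (3.2) gives $\operatorname{Re}\Gamma\ge K(1+4c^2)/2$ for this pair. By (3.4), the two midpoint values of $s$ sum to at least $\operatorname{Re}\Gamma-(x+y)/2$. Therefore
$$K(5-4z)<5(x+y)-8(x^2+y^2).$$
On the other hand, (A) and $x+y-2xy\le\frac12$ give
$$K(5-4z)\ge5(x+y)-10xy-2z^2.$$
These contradict each other, because $8(x^2+y^2)\ge10xy+2z^2$. ∎

### Two polygons with a common edge

**Proposition 4.3.** *Let two polygons share the edge $vv'$. Let $u$ be a vertex of one and $w$ a vertex of the other, both different from $v,v'$. If $u$ and $w$ are each lower than both $v$ and $v'$, then the parameters are critical and $u,w$ form a corner at $v$ or at $v'$.*

*Proof.* Take $v'=R_3v$. Viewing a vertex from $v'$ instead of $v$ replaces $\ell$ by $1/\ell$.

**Zigzags.** Suppose $wv$ and $v'u$ are edges. Put $n=R_3n_2$. Then $u=v+2an$ and $w=v'+2bn_1$. Let
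$$N=\langle o,n\rangle,\qquad N'=\langle o,n_1\rangle,\qquad Y=Nv/a+N'v'/b .$$
The vector $o+Y/2$ is orthogonal to $n$ and $n_1$. By (A), their span is not positive definite, so $o+Y/2$ is not negative. Also
$$\langle Y,Y\rangle\le-2\operatorname{Re}(N\bar N')/(ab)\le4(|N|^2+|N'|^2).$$
Consequently
$$\frac{f(u)-f(v)}{4a^2}+\frac{f(w)-f(v')}{4b^2}=\operatorname{Re}\langle Y,o\rangle+|N|^2+|N'|^2\ge-\langle o,o\rangle>0,$$
a contradiction. The other zigzag is symmetric. We assume from now on that $u,w$ do not form a zigzag.

**The case $p\ge4$.** First suppose that one of $u,w$ is joined by an edge to $v$ or $v'$. By symmetry, let $w$ be an end at $v$, and let $u=u_k$ with $k\ge3$.

If $k\le P-2$, the pair is separated. For bent parameters this is Lemma 4.1. Otherwise (3.1) gives $\operatorname{Re}\Gamma\ge a\ell=a[k-1]\rho\ge\rho$.

If $k=P-1$, the pair is a corner, with $\Gamma=2K-1\pm it/2$. It is separated by (S1) if $\cos\varphi\ge0$, and by (S3) with $s=1$ if $t^2\ge8$. For bent $(4,4,4)$ parameters, $K\ge\frac34$ and $t^2\ge7$, so (S2) applies. Only critical parameters remain, as allowed in the statement.

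Now suppose both indices satisfy $3\le k\le P-2$, so both orders are at least 5. Exchanging $v$ and $v'$ if necessary, assume $\ell\ell'\ge1$. If $\cos\varphi\ge0$, then
$$\operatorname{Re}\Gamma\ge2\sqrt{ab}-1\ge1/(4ab)\ge\rho\rho'.$$
For bent parameters, (S3) with $s=1$ reads
$$2ab(\rho^2+\rho'^2)/(\ell\ell')\le t/\sqrt8 .$$
The right side is at least $1$ if $p\le8$, and exceeds $0.855$ if $p\ge9$. The left side is bounded as follows, where a prime refers to the second polygon.

| Diagonals | Upper bound | In general | If $p\ge9$ |
|---|---|---|---|
| both long | $2/[3]^2+2/[3]'^2$ | $\le1$ | $<0.63$ |
| long, short | $2ab/[3]^2+a/(2b)$ | $<0.95$ | $<0.85$ |
| both short | $\big(1+\frac12([3]+[3]')\big)/([3][3]')$ | $\le1$ | $<0.56$ |

For the second row, use $b\ge\cos36^\circ$ and treat $P=6$ and $P\ge7$ separately. For the third, use $[3],[3]'\ge(1+\sqrt5)/2$. So the pair is separated.

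**The case $p=3$.** Let $u$ be the third vertex of the triangle, and let $(a,x)$ refer to the $q$-gon. Then $w=u_k$ with $3\le k\le q-2$. We may assume $\ell\ge1$, that is, $B\ge A$.

Suppose $q\ge6$. By (4.1), $g\ge-C/2$. The Gram determinant of $v'-v$, $u-v$ and $(w-v)/A$ is $-2dB^2$. This gives
$$A^2|\Gamma|^2-1=\tfrac14dB^2-C^2-\tfrac14-Cg .$$
Condition (S2) says that this is at least $(M-1)(1-g)$. Since $d/4\ge\frac34-x$ and $xB^2=1-C^2$, it suffices to show
$$\tfrac34B^2\ge M+\tfrac14+\tfrac12C(M-1-C).$$
We have $B\ge[3]\ge2$ and $M\le B+1/B$, so this holds if $C\le0$. If $C>0$, then $q\ge7$ is odd, $C=1/(2B)$ and $B>2.24$. The last term is then at most $\frac14$, and the inequality holds again.

Finally suppose $q=5$, and put $\Phi=(1+\sqrt5)/2$. Adjoin a positive unit vector orthogonal to $\mathbb C^{2,1}$, and add $\sqrt h$ times it to each of $v,v',u,w$. The four vectors become null, and $f$ is unchanged. Their inner products show that
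$$u=v+v'-E_1,\qquad w=\Phi^2(v+v'-E_2),$$
where $E_j\perp v,v'$, $\langle E_j,E_j\rangle=2$ and $\langle E_1,E_2\rangle=-2ce^{\pm i\varphi}$.

Scale $o$ so that $\langle v+v',o\rangle=2$. Let $o'$ be its projection to $\{v,v'\}^\perp$, and put $\zeta_j=\frac12\langle E_j,o'\rangle$. Since $o$ is negative,
$$\tfrac12\big(f(v)+f(v')\big)<2-\|o'\|^2.$$
Put $d_1=4/3$ and $d_2=1+\Phi^{-4}$. Minimising over $o'$ gives
$$\tfrac34f(u)+\tfrac14f(w)+\|o'\|^2=3|1-\zeta_1|^2+\Phi^4|1-\zeta_2|^2+\|o'\|^2\ge\frac{d_1+d_2+2c\cos\varphi}{d_1d_2-c^2}.$$
The last fraction is at least 2 as soon as $c^2+c\cos\varphi\ge0.29$. By (A),
$$c^2+c\cos\varphi\ge1-z-\Phi/4+z/\Phi>0.46 .$$
Thus $\frac34f(u)+\frac14f(w)>\frac12(f(v)+f(v'))$, a contradiction. ∎

## 5. Corners for critical parameters

In this section the parameters are critical, and we use the notation of Lemma 2.2. Put $\theta=\gamma-m$. Note that $\lambda^2=-\bar\mu$ and $h\le\frac12$. Since $m\ge2\pi/p$,
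$$\cos m\le\cos(2\pi/p),\qquad\sqrt{\cos m}\le2\cos(\pi/p)-1.\tag{5.1}$$

### Axes

Let $W=R_3R_1R_2$, which has trace $T$. The vertices $Wv$ and $W^{-1}v$ are the ends $\delta_0$ and $\delta_2$. The group $G$ acts simply transitively on pairs consisting of a vertex and a corner there. So each corner extends to an edge path $v_k=gW^kv$, $k\in\mathbb Z$, called its *axis*.

Put $F_k=\langle v_k,o\rangle$ and
$$U_k=F_{k+1}/F_k,\qquad V_k=\overline{F_{k-1}/F_k},\qquad H_k=\lambda^{-k}(F_{k+1}-\mu F_k).$$
Thus $V_{k+1}=1/\bar U_k$, and $U_k,V_k$ have positive real parts. By Cayley–Hamilton,
$$H_{k+1}+H_{k-1}=2LH_k.$$
As $L\ge1$, the sequence $|H_k|$ is **convex**.

We may reverse an axis by replacing $F_k$ with $\bar F_{-k}$. This preserves the recurrence and the value of $|H|$ on each edge, and it exchanges $U$ and $V$.

A corner is a **peak** if $|U|,|V|<1$. It is **pinched** if
$$\operatorname{Re}U,\ \operatorname{Re}V\le\cos m\qquad\text{and}\qquad\operatorname{Im}U,\ \operatorname{Im}V>0 .$$

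We need two constraints on $(U,V)$. Both come from
$$\langle v_0,v_0\rangle=-h,\qquad\langle v_0,v_{\pm1}\rangle=-h-1,\qquad\langle v_1,v_{-1}\rangle=-h-4K-it.$$

*A linear constraint.* Let $\xi=e^{-i\pi/3}$ and $b_0=(\sqrt3t-d)/2$. Write $m=60^\circ-2\alpha$, so $\gamma=60^\circ+\alpha$. We have $\operatorname{Im}(\xi T)=2L\sin\alpha-\sin2\alpha\ge0$, that is, $t\ge\sqrt3(1+d)$. Also, $L\ge1$ gives
$$b_0-1-\cos2\alpha\ge(1-\cos\alpha)(\cos\alpha+\sqrt3\sin\alpha)\ge0 .$$
Hence
$$b_0\ge\tfrac32+d\ge\tfrac{15}8,\qquad b_0\ge1+\cos(60^\circ-m).\tag{5.2}$$
The vector $Y=\xi v_1+\bar\xi v_{-1}-b_0v_0$ satisfies
$$\langle Y,Y\rangle=h\big(2d-(b_0-1)^2\big)\le0,\qquad\langle Y,v_0\rangle=h(b_0-1)-1<0 .$$
As in (3.4), this implies $\operatorname{Re}(\langle Y,o\rangle/F_0)>0$. That is,
$$\operatorname{Re}\big(\xi(U+V)\big)>b_0.\tag{5.3}$$

*A quadratic constraint.* Let $\kappa_0=1-2z+izt/(2K)$ and
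$$Q=|U-T|^2+|V-T|^2+1-|T|^2-2\operatorname{Re}\big(\kappa_0(UV-\bar U-\bar V+\bar T)\big).$$
The Gram determinant of $o,v_{-1},v_0,v_1$ vanishes. Expanding it gives
$$(1+2h)|F_0|^2Q=-\langle o,o\rangle\det\operatorname{Gram}(v_{-1},v_0,v_1).$$
Hence $Q\le0$. With $U'=U-\mu$, $V'=V-\mu$ and $\kappa=\lambda\bar\kappa_0$, this reads
$$|U'|^2+|V'|^2-2\operatorname{Re}(\kappa_0U'V')+4(L-\operatorname{Re}\kappa)\big(L-\cos\theta-\operatorname{Re}(\bar\lambda(U'+V'))\big)\le0.\tag{5.4}$$

The inequality $\psi(2\pi/r)\ge0$, noted after (2.4), gives $0\le\operatorname{Im}\kappa_0\le\sin(2\pi/r)$. Since $\operatorname{Re}\kappa_0=\cos(2\pi/r)$ and $2\pi/r\le m$,
$$|\kappa|\le1,\qquad\operatorname{Re}\kappa\le\cos\theta,\qquad\operatorname{Im}\kappa\ge0.\tag{5.5}$$

### Descending from a peak

**Lemma 5.1.** *A peak is pinched, and it satisfies $\operatorname{Re}(1/U)\le\cos m$. The end between its two members is higher than the central vertex.*

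*Proof.* By (5.2) and (5.3), $\operatorname{Re}(\xi U)>b_0-1\ge\cos(60^\circ-m)$. So $U$ lies in a circular segment of the unit disc with a vertex at $\mu$, and
$$90^\circ+m<\arg(U-\mu)<150^\circ .$$
The same holds for $V$, so the corner is pinched.

The disc $\{\operatorname{Re}(1/U)>\cos m\}$ has outward normal $\mu^2$ at its boundary point $\mu$. So it misses the segment if $m\ge30^\circ$. If $m<30^\circ$, then on this disc
$$\operatorname{Re}(\xi U)\le\frac3{4\cos m}<\frac78\le b_0-1 .$$
In either case $U$ is outside the disc.

Consecutive ends have $\sqrt{\operatorname{Re}X}\ge2\cos(\pi/p)$. By (3.5) and (5.1), the middle end therefore has $\operatorname{Re}Z>1$. ∎

**Lemma 5.2.** *Suppose an axis has a peak at $v_0$, that $|H_0|>|H_{-1}|$, and that $f(v_0)>f(v_1)>\dots>f(v_n)$. Then its corners at $v_1,\dots,v_n$ are pinched.*

*Proof.* Put $\omega_k=\overline{H_k/H_{k-1}}$. Then
$$\omega_{k+1}=2L-1/\omega_k,\qquad U_k'=\overline{\omega_k\lambda V_k'} .$$
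Since $|\omega_0|>1$, for $k\ge1$ we have $|\omega_k-2L|<1$. In particular $|\omega_k|>1$ and $|\arg\omega_k|<30^\circ$.

We prove by induction, for $1\le k\le n$, that
$$\operatorname{Re}V_k\le\cos m,\qquad\operatorname{Im}V_k>0.\tag{5.6}$$
For $k=1$ this is Lemma 5.1.

**From $V_k$ to $U_k$.** Assume (5.6). Since $|V_k|>1$ and $\operatorname{Re}V_k>0$, we have $90^\circ\le\arg V_k'\le135^\circ+m/2$. Hence $\vartheta=\arg U_k'$ lies in $[105^\circ,210^\circ+m/2]$. By (5.3) and $|V_k'|\le|U_k'|$,
$$|U_k'|\big(\cos(\vartheta-60^\circ)+\cos30^\circ\big)>b_0-2\cos(60^\circ-m)>0 .$$
So $\vartheta<210^\circ$.

We claim that $\vartheta<180^\circ+m$. Otherwise $m<30^\circ$ and $208^\circ\le\vartheta<210^\circ$. Then $|U_k'|<2$, because $\operatorname{Re}U_k>0$. The left side above is then less than $0.04$, while the middle term exceeds $\frac{15}8-\sqrt3>0.14$. This proves the claim.

It follows that $\operatorname{Re}U_k<\cos m$ and $m<\arg U_k<90^\circ$. So the corner at $v_k$ is pinched.

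**From $U_k$ to $V_{k+1}$.** Let $k<n$, and write $V'=V_{k+1}-\mu$ and $\omega=\omega_{k+1}$. Since $|V_{k+1}|>1$ and $\arg V_{k+1}=\arg U_k$, we have $\operatorname{Im}V'>0$. Suppose for a contradiction that also $\operatorname{Re}V'>0$.

From $|\omega_k-2L|<1$ we get $|L/\omega_k-\frac23|\le\frac13$. Put $\epsilon=1-\operatorname{Re}(L/\omega_k)$ and $s=\operatorname{Im}\omega$. Then
$$\operatorname{Re}\omega\ge1+\epsilon,\qquad(\epsilon-\tfrac13)^2+s^2\le\tfrac19.\tag{5.7}$$
Set $Y=\omega\bar\mu-\bar\lambda$ and $E(\omega)=|\omega-\bar\kappa|^2+1-|\kappa|^2$. Inequality (5.4) becomes
$$E(\omega)|V'|^2+4(L-\operatorname{Re}\kappa)\big(L-\cos\theta+\operatorname{Re}(V'Y)\big)\le0 .$$
By (5.7) and $m\le52^\circ$,
$$\operatorname{Re}Y\ge\cos m-\sin\tfrac m2-\tfrac13(1-\cos m)>0 .$$
Since $V'$ lies in the first quadrant, we must have $\operatorname{Im}Y>0$, and $\operatorname{Re}(V'Y)\ge-|V'|\operatorname{Im}Y$. The resulting quadratic in $|V'|$ has nonnegative discriminant. With (5.5), this gives
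$$(\operatorname{Im}Y)^2\ge E(\omega)\frac{L-\cos\theta}{L-\operatorname{Re}\kappa}\ge\Lambda^2\frac{E(\omega)}{E(1)},\qquad\Lambda=2\sin\frac\theta2 .$$

Let $s_-=\max(0,-s)$. By (5.5), $\sqrt E$ is 1-Lipschitz and $E(\omega+is_-)\ge E(1)\ge\Lambda^2$. Therefore $\operatorname{Im}Y\ge\Lambda-s_-$.

On the other hand, $\sin\gamma-\sin m=\Lambda\sin(\gamma/2)$ and $\cos m>\frac12$. So (5.7) gives
$$\operatorname{Im}Y+s_-\le\Lambda\sin\tfrac\gamma2-\epsilon\sin m+|s|\cos m\le\Lambda\sin38^\circ+\tfrac13(1-\sin m).$$
Combining the two bounds,
$$2(1-\sin38^\circ)\sin\big(45^\circ-\tfrac34m\big)-\tfrac13(1-\sin m)\le0 .$$
But the left side is concave on $[28^\circ,52^\circ]$, and its endpoint values exceed $0.13$ and $0.009$. This contradiction proves (5.6) for $k+1$. ∎

### Neighbours at a pinched corner

**Lemma 5.3.** *Suppose a corner at $v$ is pinched.*

1. *No other corner at $v$ is pinched.*
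2. *Every lower neighbour of $v$ lies on a side containing a member of the corner that is itself lower than $v$.*

*Proof.* Let the corner be $\{\delta_0,\delta_2\}$, and write $Z_i=Z(\delta_i)$. Then $\operatorname{Im}Z_0>0>\operatorname{Im}Z_2$.

We use the following observation. Suppose (3.5) holds with $\operatorname{Im}X\ge0\ge\operatorname{Im}Z$. Then it also holds with $\operatorname{Re}Z$ in place of $Z$ and $X-i\operatorname{Im}Z$ in place of $X$. If this new value of $X$ lies in $\mathcal B$, so does the old one, by convexity and symmetry. The same applies to $Z'$ when $\operatorname{Im}Z'\ge0$.

(1) For odd $i$, we have $\operatorname{Re}X(\delta_0,\delta_i)\ge4\cos^2(\pi/p)>4\cos m$. By (3.5), $\delta_i$ is in no pinched corner.

Suppose $\{\delta_{2j},\delta_{2j+2}\}$ is pinched. Exchanging the two corners if necessary, assume $1\le j\le r/2$. Then $\operatorname{Im}Z_{2j}>0$, so $j\ge2$. By (3.2), $X=X(\delta_2,\delta_{2j})$ has $\operatorname{Im}X\ge0$. The observation gives $X\in\mathcal B(1,1)$ and $\operatorname{Im}X<2$. For $j>2$ this contradicts Proposition 4.2. For $j=2$ it contradicts $\operatorname{Im}X=t>2$.

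(2) On the four sides containing $\delta_0$ or $\delta_2$, the claim follows from Lemma 3.3 and (5.1).

Every other side contains some $\delta_{2j}$ with $2\le j\le r/2+1$ or $-r/2\le j\le-1$. We treat the first range using $\delta_2$; the second is the same with $\delta_0$ and the signs reversed.

Let $\delta$ be a lower neighbour on such a side. Then $\operatorname{Im}X(\delta_2,\delta)\ge0$, so the observation shows that $\delta_2$ and $\delta$ are not separated. By Lemma 4.1 and Proposition 4.2, only three possibilities remain. Each contradicts (3.5).

- If $\delta=\delta_3$, then $\sqrt{\operatorname{Re}X}\ge1+\sqrt{\cos m}$ by (5.1).
- If $\delta$ is the diagonal next to $\delta_3$ on $[\delta_3,\delta_4]$, then (4.1) and (5.1) give $\operatorname{Re}X\ge\rho^2+1+\cos(2\pi/p)\ge(\rho+\sqrt{\cos m})^2$.
- If $\delta=\delta_4$, then (3.5) would give $t\le\operatorname{Re}Z_2+\operatorname{Re}Z_4+|\operatorname{Im}Z_4|<1+\sqrt2<2.42$. ∎

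## 6. Proof of the theorem

We return to arbitrary parameters satisfying our assumptions.

**Lemma 6.1.** *Let $u,w$ be distinct lower neighbours of $v$ that are not neighbours of each other. Then either they have a common neighbour lower than $v$, or the parameters are critical and $u,w$ form a peak at $v$.*

*Proof.* By Proposition 4.2, $u$ and $w$ lie in polygons sharing an edge $vv'$. If $v'$ is lower than $v$, we are done. Otherwise Proposition 4.3 gives a peak at $v$ or at $v'$. A peak at $v'$ would make $v$ higher than $v'$, by Lemma 5.1. ∎

**Generic points.** Call $o$ *generic* if neighbours always have different values of $f$ and, for critical parameters, $|H_k|\ne|H_{k-1}|$ along every axis. Generic points are dense, provided none of these countably many equalities holds identically in $o$.

Neighbours are not proportional, because their difference is a positive vector. So the equalities of the first kind are not identities.

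If $|H_0|=|H_{-1}|$ held identically, then $v_1-\mu v_0$ would be an eigenvector of a conjugate of $W$, with an eigenvalue of modulus one. This eigenvalue is a root of $\zeta^2-2L\lambda\zeta+\lambda^2$, so $L=1$ and it equals $\lambda$. The eigenvector is positive, since its Hermitian square is $2(h+1)\cos m-2h>0$. On its orthogonal complement the eigenvalues are the distinct unit numbers $\lambda,\mu$. So $W_B$ would be elliptic, which is excluded.

**The open sets.** For a vertex $v$, let $O_v$ be the interior of the set of points of $\mathbf H^2_{\mathbb C}$ at which $\operatorname{Re}Z(\delta_i)>1$ for every end at $v$. It is nonempty: it contains the point $v$ if $r<\infty$, and a horoball if $r=\infty$, by (3.4).

If $o\in O_v$, then $v$ has no pinched corner. It also has no lower neighbour, since $\operatorname{Re}Z-\rho^2$ is affine on each side.

We claim that **the sets $O_v$ are pairwise disjoint.** Fix a vertex $v_*$ and a generic point $o\in O_{v_*}$.

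**Chains.** For critical parameters, orient the axis of each peak so that $|H_0|>|H_{-1}|$. Mark the directed edges $v_0\to v_1\to\cdots$ for as long as $f$ decreases, and call this path a *chain*. It is finite: convexity gives $|H_k|\to\infty$, whereas $|H_k|\le2|F_0|$ along the chain. For other parameters, mark nothing.

Call a vertex a *head* if a marked edge enters it. Heads have two properties.

**(a)** Only one marked edge enters a head. Indeed, by Lemmas 5.2 and 5.3(1), all chains entering it lie on one axis. Since $|H|$ increases across the head in the direction of each such chain, they enter from the same side.

**(b)** If a head on a chain has a lower neighbour $u$, then the chain continues to a next vertex, which is equal to $u$ or a neighbour of $u$. This is Lemma 5.3(2).

Call the connected components of the graph of marked edges *classes*; isolated vertices count as classes. By (a), each class contains at most one vertex that is not a head. The vertex $v_*$ is not a head, because it has no pinched corner.

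Contract each class to a point in the graph of neighbours. Let $D(u)$ be the resulting distance from $v_*$ to $u$. We prove two statements by induction on $n\ge0$.

- **(I$_n$)** If $D(w)=n+1$ and $w$ has a neighbour with $D=n$, then it has a lower neighbour with $D=n$.
- **(II$_n$)** If $D(w)=n+1$ and $w$ is not a head, then it has a lower neighbour with $D=n$.

*Proof that* (I$_n$) *implies* (II$_n$). Some vertex in the class of $w$ has a neighbour with $D=n$. Suppose this vertex is a head. By (I$_n$) and (b), its chain continues to another head that has a neighbour with $D=n$. Repeating this contradicts the finiteness of the chain. So the vertex is not a head, and therefore equals $w$. Now apply (I$_n$).

*Proof of* (I$_n$), *assuming* (II$_{n-1}$) *if $n\ge1$.* Let $v$ be a lowest neighbour of $w$ among those with $D=n$. Suppose that $w$ is lower than $v$.

If $v$ were a head, (b) would give a neighbour of $w$ that is lower than $v$ and lies in the class of $v$. So $v$ is not a head. Also $v\ne v_*$, since $v$ has a lower neighbour. Hence $n\ge1$.

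By (II$_{n-1}$), $v$ has a lower neighbour $u$ with $D(u)=n-1$. The vertices $u$ and $w$ are distinct and are not neighbours, so Lemma 6.1 applies.

Any common neighbour of $u$ and $w$ has $D=n$, so it is not lower than $v$. Hence $u,w$ form a peak at $v$. But then one of the edges $vu$, $vw$ is marked. This is impossible, because $D$ changes along both. The induction is complete.

**Conclusion.** Every vertex $v\ne v_*$ either is a head, and so has a pinched corner, or has a lower neighbour. In both cases $o\notin O_v$. Since generic points are dense and the sets $O_v$ are open, they are pairwise disjoint.

Thus $gO_v\cap O_v=\varnothing$ for the base vertex $v$ and every $g\in G\setminus G_0$. The dihedral group $G_0$ is represented faithfully and discretely, because $I_1I_2$ has order $r$ if $r<\infty$ and is a nontrivial unipotent if $r=\infty$. Hence the representation of $G$ is discrete and faithful.

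The hypothesis on $W_B$ was used only for critical parameters: in Lemma 2.2 to obtain $L\ge1$, and above when $L=1$. There are no critical parameters for $p\le8$, and for $p=9$ condition (A) alone gives $L>1$. This proves the second assertion of the theorem. ∎
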